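\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\paragraph*{Proof}}{\par\medskip}
\newcommand\qed{\hfill$\square$}

\newcommand\CC{{\mathcal C}}
\newcommand\OO{{\mathcal O}}
\newcommand\MM{{\mathcal M}}
\newcommand\NN{{\mathcal N}}
\newcommand\gal{{\mathrm{Gal}}}
\newcommand\GL{{\mathrm{GL}}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\ns{{C_{\mathrm{ns}}^+}}
\newcommand\eps\varepsilon
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\height{{\mathrm h}}
\newcommand\mob{{\mathfrak m}}

\title{Uniform Bounds for Integral $j$-Invariants on Modular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

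\begin{document}

\maketitle

\begin{abstract}
We show that, under the Runge condition, the $S$-integral points of a modular curve have
height $O(\mu^{1/2+\eps})$, where~$\mu$ is the degree of~$j$, uniformly in the level, the
number field and~$S$. The exponent previously known was~$4$. Over~$\Q$ we bound the height
by an absolute constant. It follows that if~$j$ is an integer with ${\log|j|>10^6}$, then
the modular polynomial $\Phi_N(j,Y)$ is irreducible for every~$N$.

\bigskip

AMS Mathematics Subject Classification 11G18 (primary), 11G05, 11G16, 11G50 (secondary).
\end{abstract}

\section{Introduction}

Fix an integer ${N\ge2}$ and a subgroup~$G$ of $\GL_2(\Z/N\Z)$. We write~$X_G$ for the
associated modular curve, $Y_G$ for the complement of its cusps, and~$\mu$ for the degree of
${j\colon X_G\to\mathbb P^1}$. Let~$K$ be a number field over which~$X_G$ is defined, that
is, ${K\supseteq\Q(\zeta_N)^{\det G}}$, and let~$S$ be a finite set of places of~$K$
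containing the infinite ones. The set $Y_G(\OO_S)$ is formed by the points ${P\in Y_G(K)}$
whose $j$-invariant is an $S$-integer, and $\height(P)$ is the absolute logarithmic height
of $j(P)$. Let $\CC(G,K)$ be the set of $\gal(\bar K/K)$-orbits of cusps. The
\textsl{Runge condition} is the inequality
\begin{equation}
\label{erunge}
|\CC(G,K)|>|S|.
\end{equation}

Under this condition Bilu and Parent \cite[Theorems~1.1 and~1.2]{BP08} bounded $\height(P)$
for ${P\in Y_G(\OO_S)}$. Their bound is ${30|G|N^2\log N}$ when ${K=\Q}$ and
${S=\{\infty\}}$, and is exponential in~$|S|$ in general; see also~\cite{BP11}.
Zywina~\cite{Zy24} removed the dependence on~$S$, proving that
${\height(P)\le4(\mu+4)^4\log N}$ for ${N>2}$. This is the best general bound that we know
of. Our first result says that over~$\Q$ the curve need not appear in the bound at all.

\begin{theorem}
\label{tq}
Let ${K=\Q}$, assume~(\ref{erunge}), and let ${P\in Y_G(\OO_S)}$.
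\begin{enumerate}
\item
If ${S=\{\infty\}}$, then ${\height(P)\le10^6}$.
\item
For arbitrary~$S$ we have ${\height(P)\le C}$, where~$C$ is an effective absolute constant.
\end{enumerate}
\end{theorem}

Over arbitrary number fields we lower Zywina's exponent from~$4$ to ${1/2+\eps}$.

\begin{theorem}
\label{tk}
Let~$K$ be any number field, assume~(\ref{erunge}), and let ${P\in Y_G(\OO_S)}$. Then
\begin{equation}
\label{elin}
\height(P)\le200\,\mu\log\mu.
\end{equation}
Moreover, for every ${\eps>0}$ there is an effective constant $C(\eps)$, depending only
on~$\eps$, such that
\begin{equation}
\label{esqrt}
\height(P)\le C(\eps)\,\mu^{1/2+\eps}.
\end{equation}
\end{theorem}

Since ${\mu\le N^3}$, this gives ${\height(P)\ll_\eps N^{3/2+\eps}}$, to be compared with
${N^{12}\log N}$ in~\cite{Zy24}. One may ask whether Theorem~\ref{tq} holds with a single
constant for all number fields. It does not.

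\begin{proposition}
\label{pcm}
There is a sequence of quadruples $(G,K,S,P)$ as in Theorem~\ref{tk} for which
${\mu\to\infty}$ and ${\height(P)\gg\log\mu/\log\log\mu}$.
\end{proposition}

Theorem~\ref{tq} can be read as a form of Hilbert's irreducibility theorem that is uniform
in the level.

\begin{corollary}
\label{cirr}
Let ${j\in\Z}$ satisfy ${\log|j|>10^6}$. Then for every~$N$ the fiber of ${X_1(N)\to X(1)}$
above~$j$ is irreducible over~$\Q$, and so is the modular polynomial $\Phi_N(j,Y)$.
\end{corollary}

By \cite[Theorem~4.3]{BELOV}, such a~$j$ is not the image of an isolated point of any
$X_1(N)$. Thus only finitely many integers are isolated $j$-invariants. The same question
for rational numbers was raised in~\cite{BELOV}; Bourdon~\cite{Bo26} answered it for levels
with at most two prime factors.

Two things are left undecided. First, we do not find the best constant in
Theorem~\ref{tq}. The CM point of $X_0(163)$ shows that it is at least
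${3\log640320>40}$. Second, there is a gap between Proposition~\ref{pcm}
and~(\ref{esqrt}). The exponent $1/2$ is the one known for the special curves $X_0(p)$ over
imaginary quadratic fields~\cite{LF16}. A bound $o(\mu^{1/2})$, combined with the isogeny
estimate of~\cite{Pe01}, would exclude non-CM integral points of $X_0(p)$ over all these
fields at once for large~$p$.

Let us also mention that Turcas~\cite{Tu26} deduces from the Bombieri--Lang conjecture a
bound for the index of the adelic Galois image of a non-CM curve in terms of $[K:\Q]$. This
would bound $\height(P)$ in terms of $[K:\Q]$. He reports a very recent announcement by
Alp\"oge, given without proofs, of that conjecture and of a positive answer to Serre's
uniformity question. We use none of these statements.

As in~\cite{BP08}, we apply the product formula to a product of Siegel functions, which we
write in terms of N\'eron local heights of torsion points (sums of such local heights were
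used by Hindry and Silverman~\cite{HS88}). Instead of finding the exponents by linear
algebra, we allow them to be real and write them down by Fourier and M\"obius inversion.
This is an explicit form of the rank theorem of Kubert and Lang \cite[Chapter~2]{KL81}, and
it gives exponents bounded by an absolute constant. After the preparations of
Sections~\ref{scusp} and~\ref{sloc}, we obtain in Section~\ref{sineq} a height bound that
is only logarithmic in the level. Section~\ref{ssqrt} proves~(\ref{esqrt}).
Theorem~\ref{tq} is proved in Sections~\ref{sorb} and~\ref{sq} by playing the logarithmic
bound against an isogeny estimate. That strategy is due to Bilu and Parent. Le~Fourn and
Lemos~\cite{LL21} and Furio and Lombardo~\cite{FL23} used it to obtain absolute bounds for
one family of groups, of index~$3$ in the normalizer of a non-split Cartan subgroup.
Proposition~\ref{pcm} is proved in Section~\ref{scm}.

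\subsection{Notation, conventions}

We put ${d=[K:\Q]}$ and ${d_v=[K_v:\Q_v]}$. The absolute value $|\cdot|_v$ extends a
standard absolute value of~$\Q$, and one extension of it to~$\bar K$ is fixed. We write
${e(z)=e^{2\pi iz}}$ and ${B_2(t)=t^2-t+1/6}$. The M\"obius function is~$\mob$, and
$\sigma_0(N)$ is the number of divisors of~$N$. All implied constants are effective, and
they are absolute unless we say otherwise.

For~$\tau$ in the standard fundamental domain~$D$ of $\SL_2(\Z)$ we put
${y=\mathrm{Im}\,\tau\ge\sqrt3/2}$. By \cite[Proposition~2.1]{BP08} we have
${|j(\tau)-e(-\tau)|\le2400}$, whence
\begin{equation}
\label{ejy}
\log^+|j(\tau)|\le2\pi y+2.5,\qquad y\ll1+\log^+|j(\tau)|.
\end{equation}

We shall often use the following form of the integral test. If ${g\colon\R\to[0,\infty)}$
is integrable, first non-decreasing and then non-increasing, then for ${s>0}$ and
${t\in\R}$
\begin{equation}
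\label{eint}
\Bigl|\sum_{m\in\Z}g(t+ms)-\frac1s\int_\R g\Bigr|\le\max g.
\end{equation}

\section{Cusps and Primitive Vectors}
\label{scusp}

Let $E/K$ be an elliptic curve with invariant~$j$. Put
${\MM_N=\mathrm{Hom}(E[N],N^{-1}\Z/\Z)}$, a free $\Z/N\Z$-module of rank~$2$, and let
${V=V_N}$ be the set of its elements of order~$N$. The \textsl{density} of ${U\subseteq V}$
is ${\delta(U)=|U|/|V|}$.

\begin{lemma}
\label{ldual}
A subgroup of $\mathrm{Aut}(E[N])$ has as many orbits on~$V_N$ as on the points of
order~$N$ of~$E$.
\end{lemma}

\begin{proof}
For ${M\mid N}$ the Fourier transform identifies the invariant functions on $E[M]$ with
those on~$\MM_M$. Hence these two sets have equally many orbits. Sort their elements by
order and apply M\"obius inversion.\qed
\end{proof}

Call ${H\subseteq\mathrm{Aut}(E[N])}$ a \textsl{Runge group} of level~$N$ if it
contains~$-1$ and the image of $\gal(\bar K/K)$, and has more than~$|S|$ orbits on~$V_N$.
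We denote by $\mu(H)$ the index of ${H\cap\SL_2(\Z/N\Z)}$ in $\SL_2(\Z/N\Z)$. The latter
group is transitive on~$V$, so every $H$-orbit has density at least $1/\mu(H)$.

\begin{lemma}
\label{lmod}
Assume~(\ref{erunge}), and let ${P\in Y_G(K)}$ have ${j(P)\ne0,1728}$. Then there is a
curve $E/K$ of invariant $j(P)$ with a Runge group~$H$ of level~$N$ such that
${\mu(H)=\mu}$.
\end{lemma}

\begin{proof}
This is the usual dictionary \cite{DR73,RSZ22}. Let ${\Delta=\gal(K(\zeta_N)/K)}$, viewed
in $(\Z/N\Z)^\times$, and put ${H=\{g\in\pm G:\det g\in\Delta\}}$. The point~$P$ comes from
a curve $E/K$ whose Galois image lies in~$\pm G$ for a suitable basis of $E[N]$. By the
Weil pairing, this image lies in~$H$. The field of modular functions of level~$N$ over
$K(\zeta_N)$ is Galois over $K(j)$, with group ${\{g:\det g\in\Delta\}/\pm1}$, and the
fixed field of~$H$ is $K(X_G)$. The decomposition groups above ${j=\infty}$ are the
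stabilizers of the pairs~$\pm x$, where~$x$ is a vector of order~$N$. Hence $\CC(G,K)$ is
in bijection with the set of $H$-orbits of such vectors. (Conventions in the literature
differ by a transposition, which by Lemma~\ref{ldual} does not change the count.)\qed
\end{proof}

\begin{lemma}
\label{llev}
Let~$H$ be a Runge group of level~$N$. There is a divisor~$M$ of~$N$ with
${2\le M\le\mu(H)}$ such that the reduction~$H'$ of~$H$ modulo~$M$ is a Runge group.
Also, ${\mu(H')\le\mu(H)}$.
\end{lemma}

\begin{proof}
The pull-back of~$H$ to $\SL_2(\Z)$ is a congruence subgroup of index $\mu(H)$
containing~$-1$. Its level~$M$ is the least common multiple of its cusp widths~\cite{Wo64}.
By a theorem of Larcher~\cite{La82}, $M$ is itself a width. (Indeed, the $p$-part of the
width at a primitive vector depends only on that vector modulo the $p$-part of~$N$.) Thus
${M\le\mu(H)}$. Now~$H$ contains the kernel of ${\SL_2(\Z/N\Z)\to\SL_2(\Z/M\Z)}$, which is
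transitive on each fiber of ${V_N\to V_M}$. So~$H$ and~$H'$ have equally many orbits, and
in particular ${M\ge2}$. The last assertion is clear.\qed
\end{proof}

The role of the $v$-nearest cusp of~\cite{BP08} will be played by a vector ${x_v\in V}$.
If~$v$ is finite and ${|j|_v>1}$, then ${E(\bar K_v)\cong\bar K_v^\times/q^\Z}$ with
${|q|_v=|j|_v^{-1}}$, and we put ${x_v(u)=\log|u|_v/\log|q|_v\bmod\Z}$. If~$v$ is infinite,
we fix an isomorphism ${E(\bar K_v)\cong\C/(\Z\tau+\Z)}$ with ${\tau=\tau_v\in D}$. For
integers $c,b$ we define ${[c,b]\in\MM_N}$ by
$$
[c,b](a_1\tau+a_2)=ba_1-ca_2\qquad(a_1,a_2\in N^{-1}\Z),
$$
and we put ${x_v=[0,1]}$.

\section{Estimates for Local Heights}
\label{sloc}

Let~$\lambda_v$ be the N\'eron local height on ${E(\bar K_v)\setminus\{0\}}$, normalized as
in \cite[Chapter~VI]{Si94}. Throughout this section ${F\colon\MM_N\to\R}$ is an even
function, vanishing outside~$V$, with
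\begin{equation}
\label{ef}
\sum_xF(x)=0,\qquad\sum_x|F(x)|\le2N^2.
\end{equation}
For ${x\in\MM_N}$ and ${a\in E[N]}$ we define
$$
\Psi(x)=\sum_{k\ge1}\frac{\mob(k)}{k^2}F(kx),\qquad
n(a)=\frac1{N^2}\sum_{x\in\MM_N}\Psi(x)e(-x(a)),\qquad
\Lambda_v=2\pi^2\sum_{a\ne0}n(a)\lambda_v(a).
$$
The function ${x\mapsto F(kx)}$ is a rearrangement of~$F$ if~$k$ is prime to~$N$, and is
zero otherwise. Hence~$n$ is real and even, ${n(0)=0}$, and
\begin{equation}
\label{en}
|n(a)|\le2\sum_{k\ge1}\frac{|\mob(k)|}{k^2}=\frac{30}{\pi^2}.
\end{equation}
Fourier inversion and M\"obius inversion give
\begin{equation}
\label{einv}
\sum_{a\ne0}n(a)\cos2\pi x(a)=\Psi(x),\qquad\sum_{b\ge1}\frac{\Psi(bx)}{b^2}=F(x).
\end{equation}
We shall combine these with the expansion
${B_2(t)=\pi^{-2}\sum_{b\ge1}b^{-2}\cos2\pi bt}$, valid for ${0\le t\le1}$.

\subsection{The archimedean places}

For an infinite place~$v$ and a function~$W$ on~$V$ we put
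\begin{equation}
\label{efv}
f_v(W)=2\pi\Biggl(yW(x_v)+\sum_{c=1}^{N^2}\ \sum_{\gcd(b,c)=1}W([c,b])
\frac y{|c\tau+b|^2}\Biggr).
\end{equation}

\begin{proposition}
\label{par}
If~$v$ is infinite, then ${|\Lambda_v-f_v(F)|\le88}$.
\end{proposition}

\begin{proof}
Let ${a=a_1\tau+a_2}$ be a non-zero point of $E[N]$, with ${0\le a_1<1}$, and put
${q=e(\tau)}$, ${u=e(a)}$. By \cite[Theorem~VI.3.4]{Si94},
$$
\lambda_v(a)=\pi yB_2(a_1)-\log|1-u|-\sum_{m\ge1}\log\bigl|(1-q^mu)(1-q^m/u)\bigr|.
$$
For ${c\ge1}$ Poisson summation gives
$$
\sum_{b\in\Z}e(ba_1-ca_2)\frac y{|c\tau+b|^2}
=\frac\pi c\sum_{m\in a_1+\Z}e\bigl(-c(m\,\mathrm{Re}\,\tau+a_2)\bigr)e^{-2\pi cy|m|}.
$$
On taking real parts and summing over~$c$, we get~$\pi$ times the logarithmic terms of
$\lambda_v(a)$. This yields Kronecker's formula in the shape
$$
\pi\lambda_v(a)=y\sum_{b\ge1}\frac{\cos2\pi ba_1}{b^2}
+\sum_{c\ge1}\sum_{b\in\Z}\cos\bigl(2\pi[c,b](a)\bigr)\frac y{|c\tau+b|^2}.
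$$
By~(\ref{einv}),
\begin{equation}
\label{erows}
\frac{\Lambda_v}{2\pi}=yF(x_v)+\sum_{k\ge1}\frac{\mob(k)}{k^2}\sum_{c\ge1}\rho_k(c),
\qquad\rho_k(c)=\sum_{b\in\Z}F([kc,kb])\frac y{|c\tau+b|^2}.
\end{equation}
The change in the order of summation is allowed because~$\rho_k$ depends only on~$k$
modulo~$N$, and $\sum_c\rho_k(c)$ converges, as we are about to see. The terms with
${kc\le N^2}$ add up to the double sum in~(\ref{efv}), with ${W=F}$. It remains to estimate
the others.

Fix~$k$. Let $s(c)$ be the sum of $F([kc,kb])$ over~$b$ modulo~$N$, and let $s^+(c)$ be the
sum of the absolute values. Applying~(\ref{eint}) to each residue class, we find
$$
\Bigl|\rho_k(c)-\frac{\pi s(c)}{Nc}\Bigr|\le\frac{s^+(c)}{c^2y}.
$$
Both~$s$ and~$s^+$ have period~$N$. By~(\ref{ef}), the sum of~$s$ over any interval has
absolute value at most~$N^2$, and the sum of~$s^+$ over a period is at most~$2N^2$. So for
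every integer ${A\ge1}$ partial summation gives
$$
\Bigl|\sum_{c\ge A}\rho_k(c)\Bigr|\le\frac{\pi N}A
+\frac{2N^2}y\Bigl(\frac1{A^2}+\frac1{NA}\Bigr)
\le2N^2\Bigl(\frac{2.73}{NA}+\frac{1.16}{A^2}\Bigr).
$$
We use this with ${A=A_k=\lfloor N^2/k\rfloor+1}$. Since ${A_k\ge\max\{N^2/k,1\}}$, we have
$$
\sum_{k\ge1}\frac1{k^2A_k}\le\frac{2\log N+2}{N^2},\qquad
\sum_{k\ge1}\frac1{k^2A_k^2}\le\frac2{N^2}.
$$
Thus the terms of~(\ref{erows}) with ${kc>N^2}$ contribute at most
${10.92(1+\log N)/N+4.64<14}$ in absolute value, and ${28\pi<88}$.\qed
\end{proof}

\subsection{The non-archimedean places}

For a finite place~$v$ we put ${f_v(W)=W(x_v)\log|j|_v}$ if ${|j|_v>1}$, and ${f_v(W)=0}$
otherwise.

\begin{proposition}
\label{pnar}
If~$v$ is finite, then ${|\Lambda_v-f_v(F)|\le-60\log|N|_v}$.
\end{proposition}

\begin{proof}
Suppose that ${|j|_v\le1}$, so that~$E$ has good reduction over a finite extension
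of~$K_v$. By \cite[Theorem~VI.4.1]{Si94}, $\lambda_v(a)$ vanishes outside the formal group.
On the formal group it equals ${-\log|t(a)|_v>0}$, where~$t$ is the standard parameter.
Weierstrass preparation for the series ${[N](t)=Nt+\cdots}$ shows that
${\sum_{a\ne0}\lambda_v(a)=-\log|N|_v}$. We conclude by~(\ref{en}).

Now suppose that ${|j|_v>1}$. Represent~$a$ by~$u$ with ${|u|_v=|q|_v^{a_1}}$ and
${0\le a_1<1}$, so that ${x_v(a)=a_1}$. By \cite[Theorem~VI.4.2]{Si94},
$$
\lambda_v(a)=\tfrac12B_2(a_1)\log|j|_v-\log|1-u|_v.
$$
By~(\ref{einv}), the first term contributes exactly $f_v(F)$ to~$\Lambda_v$. The second
term is non-negative, and it vanishes unless~$u$ is an $N$-th root of unity. Its sum over
${a\ne0}$ is therefore ${-\log|N|_v}$, and we conclude by~(\ref{en}) again.\qed
\end{proof}

\section{A Weighted Runge Inequality}
\label{sineq}

In this section~$H$ is any subgroup of $\mathrm{Aut}(E[N])$ that contains~$-1$ and the
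Galois image.

\begin{proposition}
\label{pkey}
Let ${W\colon V\to[0,\infty)}$ be an $H$-invariant function with mean value~$1$. Then
$$
\height(j)\le\sum_v\frac{d_v}df_v(W)+60\log N+91.
$$
\end{proposition}

\begin{proof}
The function ${F=W-1}$ on~$V$, extended by zero, is even and satisfies~(\ref{ef}). The
corresponding function~$n$ is Galois-invariant, so~$\Lambda_v$ does not depend on the
extension of~$v$ to $K(E[N])$. Torsion points have canonical height zero, and the canonical
height is the weighted sum of the local heights \cite[Theorem~VI.2.1]{Si94}. Hence
${\sum_vd_v\Lambda_v=0}$. Propositions~\ref{par} and~\ref{pnar} now give
$$
\sum_v\frac{d_v}df_v(1)\le\sum_v\frac{d_v}df_v(W)+60\log N+88.
$$
For finite~$v$ we have ${f_v(1)=\log^+|j|_v}$. For infinite~$v$ we have
${f_v(1)\ge2\pi y\ge\log^+|j|_v-2.5}$ by~(\ref{ejy}).\qed
\end{proof}

\begin{corollary}
\label{ckey}
Let ${U\subseteq V}$ be a non-empty $H$-stable set containing none of the vectors~$x_v$.
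Then
$$
\height(j)\le\frac{40\log N+32}{\delta(U)}+60\log N+91.
$$
\end{corollary}

\begin{proof}
Take ${W=\mathbf1_U/\delta(U)}$. Then ${f_v(W)=0}$ for finite~$v$. For infinite~$v$,
(\ref{eint}) gives
$$
\delta(U)f_v(W)\le2\pi\sum_{c=1}^{N^2}\Bigl(\frac\pi c+\frac1{c^2y}\Bigr)\le40\log N+32.
$$
The corollary follows.\qed
\end{proof}

If ${j\in\OO_S}$, then~$x_v$ is defined only for places in~$S$. So, when~$H$ is a Runge
group, at least one $H$-orbit can serve as~$U$.

\section{Proof of Theorem~\ref{tk}}
\label{ssqrt}

The Runge condition forces ${\mu\ge2}$, so we may assume that ${j=j(P)\ne0,1728}$. By
Lemmas~\ref{lmod} and~\ref{llev}, after changing~$N$ we have a curve $E/K$ of invariant~$j$
and a Runge group~$H$ of level~$N$ with ${2\le N\le\mu}$ and ${\mu(H)\le\mu}$.
Corollary~\ref{ckey} gives
$$
\height(P)\le\mu(40\log\mu+32)+60\log\mu+91\le200\,\mu\log\mu,
$$
which is~(\ref{elin}).

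For~(\ref{esqrt}) we choose~$W$ with more care. At an infinite place we shall discard the
orbit that contributes most, which need not be the orbit of~$x_v$. We write ${A\lesssim B}$
if ${A\ll_\eps\mu^\eps B}$ for every ${\eps>0}$. Thus $\log N$, $\sigma_0(N)$ and
$N/\varphi(N)$ are all ${\lesssim1}$. Put ${H_1=H\cap\SL_2(\Z/N\Z)}$. We have
${|H_1|\gg N^3/\mu}$ and ${|\det H|\ge[K(\zeta_N):K]\ge\varphi(N)/d}$. Therefore
\begin{equation}
\label{eq}
Q:=N^4/|H|\lesssim d\mu.
\end{equation}

\subsection{Two lemmas on orbits}

Fix a determinant form on~$\MM_N$, and denote by $O(x)$ the $H$-orbit of ${x\in V}$.

\begin{lemma}
\label{lpair}
Let ${x,x'\in V}$ and ${g=\gcd(\det(x,x'),N)}$. At most~$g^2$ elements of $\GL_2(\Z/N\Z)$,
and exactly~$g$ elements of $\SL_2(\Z/N\Z)$, fix both~$x$ and~$x'$. In particular,
${|O(x)|\,|O(x')|\ge|H|/g^2}$.
\end{lemma}

\begin{proof}
In a suitable basis ${x=(1,0)}$ and ${x'=(t,c)}$, with ${\gcd(c,N)=g}$. The elements in
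question are the matrices $\left(\begin{smallmatrix}1&b\\0&u\end{smallmatrix}\right)$ with
${bc=(u-1)c=0}$.\qed
\end{proof}

\begin{lemma}
\label{lrow}
Let ${x_0\in V}$, let~$O$ be an $H$-orbit, and for ${c\in\Z}$ put
${O_c=\{x\in O:\det(x_0,x)=c\}}$. Then
$$
|O_c|/|O|\lesssim\gcd(c,N)\sqrt\mu/N.
$$
\end{lemma}

\begin{proof}
It suffices to prove this when~$O$ is an $H_1$-orbit and ${\nu=|O_c|>0}$. Put
${g=\gcd(c,N)}$ and ${\sigma=\sigma_0(N)}$. Choose a basis of determinant~$1$ beginning
with~$x_0$, so that the elements of~$O_c$ are of the form ${z=(t,c)}$. Fix one of them,
${z_0=(t_0,c)}$.

For some ${g_1\mid N}$, at least $\nu/\sigma$ elements of~$O_c$ satisfy
${\gcd(t-t_0,N)=g_1}$. There are at most $N/g_1$ such elements, so ${g_1\le\sigma N/\nu}$.
On them ${\det(z_0,z)=c(t_0-t)}$ takes at least $\nu/(\sigma g)$ distinct values, and the
greatest common divisor of each value with~$N$ is at most~$gg_1$. Pairs with distinct
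determinants lie in distinct $H_1$-orbits of ${O\times O}$. By Lemma~\ref{lpair}, each of
these orbits has at least $|H_1|/(gg_1)$ elements. Hence
$$
|O|^2\ge\frac\nu{\sigma g}\cdot\frac{|H_1|}{gg_1}\ge\frac{\nu^2|H_1|}{\sigma^2g^2N}
\gg\frac{\nu^2N^2}{\sigma^2g^2\mu},
$$
as required.\qed
\end{proof}

\subsection{Estimating an infinite place}

Fix an infinite place~$v$. The lattice ${y^{-1/2}(\Z\tau+\Z)}$ has covolume~$1$. The map
${y^{-1/2}(c\tau+b)\mapsto[c,b]}$ identifies its quotient modulo~$N$ with~$\MM_N$, and we
use on~$\MM_N$ the determinant coming from the lattice. For a primitive lattice
vector~$\omega$ let $O(\omega)$ be the orbit of its class, and put
$$
\kappa(\omega)=\frac1{\delta(O(\omega))\,|\omega|^2}.
$$
Let~$\Omega$ be the set of primitive vectors with ${|\omega|\le N^{10}}$. For an orbit~$O$
put ${W_O=\mathbf1_O/\delta(O)}$. We claim that
\begin{equation}
\label{etrunc}
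f_v(W_O)\ll1+\sum_{\omega\in\Omega,\ O(\omega)=O}\kappa(\omega).
\end{equation}
Indeed, $f_v(W_O)$ is~$\pi$ times the sum of $\kappa(\omega)$ over the primitive~$\omega$
with ${O(\omega)=O}$ and ${|c|\le N^2}$. Every orbit has density at least $N^{-2}$, so
Corollary~\ref{ckey} gives ${\height(j)\ll N^2\log N}$. Also ${d\le2|S|\le2N^2}$. Hence
${y\ll N^5}$ by~(\ref{ejy}). For fixed~$c$, by~(\ref{eint}), the sum of $|\omega|^{-2}$
over ${|\omega|>N^{10}}$ is ${\ll\sqrt y\,N^{-10}\ll N^{-7}}$. Multiplying by the number of
values of~$c$ and by ${1/\delta(O)\le N^2}$, we obtain~(\ref{etrunc}).

Choose ${\omega_0\in\Omega}$ at which~$\kappa$ is maximal, and put
${T_v=\kappa(\omega_0)}$ and ${O_v=O(\omega_0)}$.

\begin{proposition}
\label{psecond}
We have
\begin{align}
\label{eone}
\sum_{\omega\in\Omega,\ \omega\ne\pm\omega_0}\kappa(\omega)&\lesssim\sqrt Q,\\
\label{etwo}
\sum_{\omega\in\Omega,\ O(\omega)=O}\kappa(\omega)&\lesssim Q/T_v+\sqrt\mu
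\qquad\text{for every orbit }O\ne O_v.
\end{align}
\end{proposition}

\begin{proof}
If ${\omega,\omega'\in\Omega}$ and ${\omega'\ne\pm\omega}$, then
${1\le|\det(\omega,\omega')|\le|\omega||\omega'|\le N^{20}}$. Lemma~\ref{lpair} therefore
gives ${\kappa(\omega)\kappa(\omega')\le Q}$. In particular ${\kappa(\omega)\le\sqrt Q}$
for ${\omega\ne\pm\omega_0}$.

To prove~(\ref{eone}), split~$\Omega$ into $O(\log N)$ classes, defined by
${m\le|O(\omega)|<2m}$ with~$m$ a power of~$2$. Let~$\omega_1$ be a shortest vector of one
class. We have just seen that~$\pm\omega_1$ contribute at most $2\sqrt Q$ to~(\ref{eone}).
For any other~$\omega$ of the class, the integer ${c=\det(\omega_1,\omega)}$ satisfies
$$
\gcd(c,N)\ge g_0:=\sqrt{|H|}/2m,\qquad|\omega|^2\ge|\omega||\omega_1|\ge|c|,
$$
the first inequality by Lemma~\ref{lpair}. The lattice vectors with a given~$c$ lie on a
line at distance $|c|/|\omega_1|$ from the origin, with spacing~$|\omega_1|$.
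By~(\ref{eint}), the sum of ${\min\{|\omega|^{-2},|c|^{-1}\}}$ over them is at most
${(\pi+1)/|c|}$. So the rest of the class contributes
$$
\ll\frac{N^2}m\sum_{g\mid N,\ g\ge g_0}\ \sum_{1\le c\le N^{20},\ g\mid c}\frac1c
\lesssim\frac{N^2}{mg_0}=2\sqrt Q.
$$
This proves~(\ref{eone}).

To prove~(\ref{etwo}), let ${x_0\in V}$ be the class of~$\omega_0$, and let~$B$ be its
stabilizer in~$H$, so that ${|B|=|H|/|O_v|}$. Take a basis of determinant~$1$ beginning
with~$x_0$. An element of~$B$ then acts by ${(t,c)\mapsto(t+bc,uc)}$, with~$u$ a unit. Let
${O'\subseteq O}$ be a $B$-orbit. The number ${g=\gcd(c,N)}$ is constant on~$O'$, and
${|O'|\ge|B|/g^2}$ by Lemma~\ref{lpair}.

The elements of~$B$ with ${uc=c}$ form a group, which acts by translations on the vectors
$(t,c)$. Hence ${O'_c=O'\cap O_c}$ is either empty or a coset of a subgroup of
$(\Z/N\Z)x_0$. In the second case, the lattice vectors~$\omega$ with
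${\det(\omega_0,\omega)=c}$ and class in~$O'$ form a progression with difference
$(N/|O'_c|)\omega_0$. For ${c\ne0}$, by~(\ref{eint}), the sum of $|\omega|^{-2}$ over this
progression is at most
$$
\frac{\pi|O'_c|}{N|c|}+\frac{|\omega_0|^2}{c^2}.
$$
The value ${c=0}$ does not occur in~(\ref{etwo}), since ${O\ne O_v}$. The values that occur
for~$O'$ are multiples of~$g$, so the second terms add up to
${\ll|\omega_0|^2/g^2\le|\omega_0|^2|O'|/|B|}$. We now sum over all~$O'$ and multiply by
$|V|/|O|$. The left-hand side of~(\ref{etwo}) is thus
$$
\ll N\sum_{0<|c|\le N^{20}}\frac{|O_c|}{|c|\,|O|}+\frac{|V|\,|\omega_0|^2\,|O_v|}{|H|}.
$$
By Lemma~\ref{lrow} the first term is
${\lesssim\sqrt\mu\sum_{c\le N^{20}}\gcd(c,N)/c\lesssim\sqrt\mu}$. The second term equals
${|V|^2/(T_v|H|)\le Q/T_v}$.\qed
\end{proof}

\subsection{Choosing the weight and completing the proof}

Call an infinite place~$v$ \textsl{strong} if ${T_v>d\sqrt\mu}$ and \textsl{weak}
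otherwise, and let~$k$ be the number of weak places. We discard the orbit~$O_v$ for every
strong place, and the orbit of~$x_v$ for every finite place with ${|j|_v>1}$. At most
${|S|-k}$ orbits are discarded, so at least ${k+1}$ remain. Let~$W$ be the arithmetic mean
of the functions~$W_O$ over the remaining orbits.

If~$v$ is finite, then ${f_v(W)=0}$. If~$v$ is strong, then~(\ref{eq}), (\ref{etrunc})
and~(\ref{etwo}) give ${f_v(W)\lesssim\sqrt\mu}$. If~$v$ is weak, then~(\ref{eq}),
(\ref{etrunc}) and~(\ref{eone}) give
$$
f_v(W)\lesssim1+\frac{T_v+\sqrt Q}{k+1}\lesssim1+\frac{d\sqrt\mu}{k+1}.
$$
The weights $d_v/d$ of the infinite places add up to~$1$, and those of the weak places add
up to at most $2k/d$. Therefore ${\sum_v(d_v/d)f_v(W)\lesssim\sqrt\mu}$, and
Proposition~\ref{pkey} gives~(\ref{esqrt}).\qed

\section{Galois Orbits in the Torsion of Elliptic Curves over~$\Q$}
\label{sorb}

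In this section~$E$ is an elliptic curve over~$\Q$ with ${h=\height(j_E)>41}$. It has no
complex multiplication, because the rational singular moduli have height at most
${3\log640320<41}$. Let ${\Gamma\subseteq\GL_2(\hat\Z)}$ be its adelic Galois image,
$\Gamma_p$ the $p$-adic image, and~$I$ the index of~$\Gamma$. We denote by $\ns(p^n)$ the
normalizer of a non-split Cartan subgroup of $\GL_2(\Z/p^n\Z)$.

We need three known results. The first rests on isogeny estimates. It combines Theorem~1.5
of~\cite{Fu24} with Theorem~2.3 there, which shows that the stable Faltings height is less
than $h/12$.

\begin{proposition}
\label{pfurio}
{\bf (Furio).} We have ${I<10^{21}(h/12+40)^{4.42}}$.
\end{proposition}

\begin{proposition}
\label{pbig}
{\bf (Mazur, Serre, Bilu--Parent--Rebolledo \cite{Ma78,Se81,BPR13}).} For ${p\ge17}$, the
image of~$\Gamma$ modulo~$p$ is either $\GL_2(\F_p)$ or a subgroup of $\ns(p)$.
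\end{proposition}

The four non-CM $j$-invariants with a rational isogeny of degree~$17$ or~$37$ have height
less than~$41$, so they are excluded by our assumption. The third result is
\cite[Theorem~1.1.6]{RSZ22}, completed at level~$27$ in~\cite{BBHJM} and at level~$49$
in~\cite{AZ26,Ng26}. It is used only for the second part of Theorem~\ref{tq}.

\begin{proposition}
\label{psmall}
Let ${p\le13}$. Then either~$\Gamma_p$ is conjugate to a member of an explicit finite list
of open subgroups of $\GL_2(\Z_p)$, or ${p\in\{5,7,11\}}$ and the image of~$\Gamma$
modulo~$p^2$ lies in $\ns(p^2)$.
\end{proposition}

Let~$\NN_p$ be the group of those elements of~$\Gamma$ that act trivially on the Tate
module $T_\ell E$ for every ${\ell\ne p}$. The next two lemmas are essentially known; see
\cite{Se68,Sm23,FL23,Fu24,Bo26}. We give proofs because we need them for the dual
module~$\MM_N$.

\begin{lemma}
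\label{lnp}
\begin{enumerate}
\item
If ${p\ge17}$ and~$\Gamma$ is surjective modulo~$p$, then~$\NN_p$ is transitive on
every~$V_{p^n}$.
\item
Assume that ${p\ge17}$ and~$\Gamma$ lies in $\ns(p)$ modulo~$p$, or that ${p\ge5}$
and~$\Gamma$ lies in $\ns(p^2)$ modulo~$p^2$. Then every $\NN_p$-orbit on~$V_{p^n}$ is the
full preimage of a subset of~$V_p$ of density at least $1/12$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, $\Gamma_p/\NN_p$ is a quotient of a closed subgroup of
$\prod_{\ell\ne p}\GL_2(\Z_\ell)$, and $\mathrm{PSL}_2(\F_p)$ is not a subquotient of this
product \cite[IV.3.4]{Se68}. So the image of~$\NN_p$ modulo~$p$ is a non-central normal
subgroup of $\GL_2(\F_p)$, and it contains $\SL_2(\F_p)$. By \cite[IV.3.4, Lemma~3]{Se68},
the closed commutator subgroup of~$\NN_p$ is $\SL_2(\Z_p)$, which is transitive
on~$V_{p^n}$.

In the second case the image of~$\Gamma$ modulo~$p$ has order prime to~$p$. The curve~$E$
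becomes semistable over a cyclic extension~$L$, of degree ${e\in\{1,2,3,4,6\}}$, of the
completed maximal unramified extension of~$\Q_p$. Put ${J=\gal(\bar L/L)}$.

Suppose that the reduction over~$L$ is ordinary or multiplicative. Then~$J$ acts on~$T_pE$
by triangular matrices with diagonal $(\chi,1)$, where the image of the cyclotomic
character~$\chi$ has index dividing~$e$ in~$\Z_p^\times$. If ${p\ge17}$, some element has
eigenvalues~$u$ and~$1$ modulo~$p$ with ${u\ne\pm1}$. This is impossible in $\ns(p)$, where
an element with eigenvalues in~$\F_p$ is scalar or has trace zero. Under the assumption
modulo~$p^2$, take an element with ${\chi=1+p}$. It is unipotent, hence trivial, modulo~$p$.
So it equals ${1+pA}$ modulo~$p^2$, where~$A$ lies in a copy of~$\F_{p^2}$ and has
eigenvalues~$1$ and~$0$. This is impossible as well.

Thus the reduction over~$L$ is good and supersingular, and the image of~$J$ lies
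in~$\NN_p$. Normalize the valuation of~$L$ so that~$p$ has valuation~$e$, and consider the
Newton polygon of the series $[p](t)$ of the formal group between the abscissas~$1$
and~$p^2$ \cite[\S1.10]{Se72}. If it has a break, then the break is at a point $(p,e_1)$
with ${1\le e_1<pe/(p+1)}$, and some points of order~$p$ have valuation $e_1/(p^2-p)$.
Since ${e_1<p}$, the degree of $L(E[p])/L$ would be divisible by~$p$. So there is no break,
and the points of order~$p$ have valuation $e/(p^2-1)$. It follows by induction, using the
Newton polygon of ${[p](t)-\alpha}$, that the points of order~$p^n$ have valuation
$e/(p^{2n}-p^{2n-2})$.

Consequently the $J$-orbit of a point of order~$p^n$ has size divisible by $p^{2n-2}$. Its
image in $E[p]$ has size prime to~$p$, so the orbit is the full preimage of this image.
Hence the number of $J$-orbits of points of order~$p^n$ does not depend on ${n\ge1}$. By
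Lemma~\ref{ldual} the same holds for~$V_{p^n}$, which means that the $J$-orbits
on~$V_{p^n}$ are the full preimages of those on~$V_p$. Finally, the image of~$J$ modulo~$p$
has order at least ${(p^2-1)/6}$, and the stabilizer in $\ns(p)$ of an element of~$V_p$ has
order~$2$. So the $J$-orbits on~$V_p$ have density at least $1/12$.\qed
\end{proof}

\begin{lemma}
\label{ldens}
For every~$N$, every $\Gamma$-orbit on~$V_N$ has density ${\gg I^{-1/10}}$.
\end{lemma}

\begin{proof}
Write ${N=N_1N_2}$, where~$N_1$ involves only the primes ${p\le13}$ and~$N_2$ only the
others. Let~$\Gamma'$ be the subgroup of~$\Gamma$ acting trivially on $E[p]$ for all
${p\le13}$. Its index is bounded by an absolute constant. Its image in
$\prod_{p\le13}\GL_2(\Z_p)$ lies in a product of pro-$p$ groups for distinct primes~$p$,
so this image is the product of its projections. Each projection has bounded index
in~$\Gamma_p$. By Proposition~\ref{psmall} and Lemma~\ref{lnp}, the $\Gamma_p$-orbits
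on~$V_{p^n}$ have density ${\gg1}$. Hence the $\Gamma$-orbits on~$V_{N_1}$ have density
${\gg1}$.

Let~$r$ be the number of primes ${p\ge17}$ modulo which~$\Gamma$ is not surjective. The
group $\prod_{p\mid N_2}\NN_p$ acts trivially on~$V_{N_1}$. By Proposition~\ref{pbig} and
Lemma~\ref{lnp}, its orbits on~$V_{N_2}$ have density at least $12^{-r}$. So the
$\Gamma$-orbits on ${V_N=V_{N_1}\times V_{N_2}}$ have density ${\gg12^{-r}}$. Each of
the~$r$ primes contributes to~$I$ a factor at least ${p(p-1)/2\ge p}$. Thus ${r!\le I}$,
and ${12^r\ll(r!)^{1/10}\le I^{1/10}}$.\qed
\end{proof}

\section{Proof of Theorem~\ref{tq}}
\label{sq}

We may assume that ${h=\height(P)>41}$. Let~$E$ be the curve given by Lemma~\ref{lmod}. The
image~$H$ of~$\pm\Gamma$ modulo~$N$ is contained in a Runge group, so it is a Runge group
itself. Since its determinant is surjective, ${\mu(H)\le I}$. By Lemma~\ref{llev} we may
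assume that ${2\le N\le I}$. Choose an $H$-orbit~$U$ containing none of the~$x_v$.
Corollary~\ref{ckey}, Lemma~\ref{ldens} and Proposition~\ref{pfurio} give
$$
h\ll I^{1/10}\log I\ll h^{1/2}.
$$
This proves the second part of the theorem.

Now let ${S=\{\infty\}}$. Replace~$N$ by its smallest divisor for which~$H$ is not
transitive on~$V_N$, and let~$U$ be an orbit not containing~$x_\infty$. Choose a prime
${p\mid N}$. Since~$H$ is transitive on~$V_{N/p}$, the orbit~$U$ meets all fibers of
${V_N\to V_{N/p}}$, each in the same number of elements. A fiber has at most~$p^2$
elements, so ${\delta(U)\ge1/169}$ if ${p\le13}$.

If ${p\ge17}$, we apply Proposition~\ref{pbig} and Lemma~\ref{lnp}. Were~$N$ divisible
by~$p^2$, the set~$U$ would be a union of fibers and hence all of~$V_N$. So~$p$ divides~$N$
exactly once, each fiber is a copy of~$V_p$, and~$U$ contains an $\NN_p$-orbit in it. Thus
${\delta(U)\ge1/12}$.

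In both cases Corollary~\ref{ckey} and Proposition~\ref{pfurio} give
$$
h\le6820\log N+5499\le6820\bigl(48.4+4.42\log(h/12+40)\bigr)+5499.
$$
At ${h=10^6}$ the right-hand side is less than ${7\cdot10^5}$, and from there on its
derivative in~$h$ is less than~$1$. Hence ${h<10^6}$.\qed

\paragraph{Proof of Corollary~\ref{cirr}}
Let $E/\Q$ have invariant~$j$. We have just shown that~$E$ has no Runge group for
${S=\{\infty\}}$. So~$\pm\Gamma$ is transitive on every~$V_N$, and by Lemma~\ref{ldual} on
the points of order~$N$. This is the first assertion. It implies that Galois is transitive
on the cyclic subgroups~$Z$ of order~$N$. The roots $j(E/Z)$ of $\Phi_N(j,Y)$ are distinct
because~$E$ has no complex multiplication, and the second assertion follows.\qed

\section{Proof of Proposition~\ref{pcm}}
\label{scm}

Let~$N$ be the product of the first~$r$ primes congruent to~$1$ modulo~$4$, and let~$G$ be
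the diagonal subgroup of $\GL_2(\Z/N\Z)$. Then ${\mu=\prod_{p\mid N}p(p+1)}$, so
${\log\mu\asymp r\log r}$ for large~$r$. The group~$G$ has~$3^r$ orbits on the vectors of
order~$N$. By the proof of Lemma~\ref{lmod}, ${|\CC(G,K)|\ge3^r}$ for every number
field~$K$.

The order ${R=\Z[3^r\sqrt{-1}]}$ has class number ${2\cdot3^{r-1}}$. Let~$K$ be its ring
class field and~$S$ the set of infinite places of~$K$. Then ${|S|=2\cdot3^{r-1}}$, so the
Runge condition holds. Let $E/K$ have complex multiplication by~$R$. Galois acts on $E[N]$
through $(R/NR)^\times$, which is conjugate to~$G$ because the primes dividing~$N$ split
in~$R$. Since~$j_E$ is an algebraic integer, we obtain a point ${P\in Y_G(\OO_S)}$.

A singular modulus of discriminant~$\Delta$ has height at least
${(3/\sqrt5)\log|\Delta|-9.79}$, by \cite[Proposition~4.3]{BHK20}. Here
${|\Delta|=4\cdot9^r}$. Therefore ${\height(P)\gg r\gg\log\mu/\log\log\mu}$ for
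large~$r$.\qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AZ26}
S.~Arango-Pi\~neros, D.~Zureick-Brown, $7$-adic Galois representations of elliptic curves
over the rationals via Kummer descent, arXiv:2610.06521.

\bibitem{BBHJM}
J.~S.~Balakrishnan, L.~A.~Betts, D.~R.~Hast, A.~Jha, J.~S.~M\"uller, Rational points on the
non-split Cartan modular curve of level~27 and quadratic Chabauty over number fields,
arXiv:2501.07833.

\bibitem{BHK20}
Yu.~Bilu, P.~Habegger, L.~K\"uhne, No singular modulus is a unit, \textit{IMRN} (2020).

\bibitem{BP08}
Yu.~Bilu, P.~Parent, Bounds for integral $j$-invariants and Cartan structures on elliptic
curves, arXiv preprint, July 2008.

\bibitem{BP11}
Yu.~Bilu, P.~Parent, Runge's method and modular curves, \textit{IMRN} (2011);
arXiv:0907.3306.

\bibitem{BPR13}
Yu.~Bilu, P.~Parent, M.~Rebolledo, Rational points on $X_0^+(p^r)$,
\textit{Ann. Inst. Fourier} \textbf{63} (2013).

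\bibitem{Bo26}
A.~Bourdon, On the finiteness of isolated $j$-invariants for $X_1(N)$, arXiv:2608.19354.

\bibitem{BELOV}
A.~Bourdon, \"O.~Ejder, Y.~Liu, F.~Odumodu, B.~Viray, On the level of modular curves that
give rise to isolated $j$-invariants, \textit{Adv. Math.} \textbf{357} (2019).

\bibitem{DR73}
P.~Deligne, M.~Rapoport, Les sch\'emas de modules de courbes elliptiques, in
\textit{Modular Functions of One Variable~II}, Lecture Notes in Math. \textbf{349},
Springer, 1973.

\bibitem{Fu24}
L.~Furio, Effective bounds for adelic Galois representations attached to elliptic curves
over the rationals, arXiv:2412.10340.

\bibitem{FL23}
L.~Furio, D.~Lombardo, Serre's uniformity question and proper subgroups of $C_{ns}^+(p)$,
arXiv:2305.17780.

\bibitem{HS88}
M.~Hindry, J.~H.~Silverman, The canonical height and integral points on elliptic curves,
\textit{Invent. Math.} \textbf{93} (1988).

\bibitem{KL81}
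D.~S.~Kubert, S.~Lang, \textit{Modular Units}, Springer, 1981.

\bibitem{La82}
H.~Larcher, The cusp amplitudes of the congruence subgroups of the classical modular group,
\textit{Illinois J. Math.} \textbf{26} (1982).

\bibitem{LF16}
S.~Le~Fourn, Surjectivity of Galois representations associated with quadratic $\Q$-curves,
\textit{Math. Ann.} \textbf{365} (2016).

\bibitem{LL21}
S.~Le~Fourn, P.~Lemos, Residual Galois representations of elliptic curves with image
contained in the normaliser of a nonsplit Cartan, \textit{Algebra Number Theory}
\textbf{15} (2021).

\bibitem{Ma78}
B.~Mazur, Rational isogenies of prime degree, \textit{Invent. Math.} \textbf{44} (1978).

\bibitem{Ng26}
Tho Nguyen Xuan, Complete classification of $7$-adic Galois images for non-CM elliptic
curves over~$\Q$, arXiv:2609.35460.

\bibitem{Pe01}
F.~Pellarin, Sur une majoration explicite pour un degr\'e d'isog\'enie liant deux courbes
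elliptiques, \textit{Acta Arith.} \textbf{100} (2001).

\bibitem{RSZ22}
J.~Rouse, A.~V.~Sutherland, D.~Zureick-Brown, $\ell$-adic images of Galois for elliptic
curves over~$\Q$, \textit{Forum Math. Sigma} \textbf{10} (2022); arXiv:2106.11141.

\bibitem{Se68}
J.-P.~Serre, \textit{Abelian $\ell$-adic Representations and Elliptic Curves}, Benjamin,
1968.

\bibitem{Se72}
J.-P.~Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques,
\textit{Invent. Math.} \textbf{15} (1972).

\bibitem{Se81}
J.-P.~Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev,
\textit{Publ. Math. IH\'ES} \textbf{54} (1981).

\bibitem{Si94}
J.~H.~Silverman, \textit{Advanced Topics in the Arithmetic of Elliptic Curves}, Springer,
1994.

\bibitem{Sm23}
H.~Smith, Ramification in division fields and sporadic points on modular curves,
\textit{Res. Number Theory} \textbf{9} (2023).

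\bibitem{Tu26}
G.~C.~Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture,
arXiv:2612.13015.

\bibitem{Wo64}
K.~Wohlfahrt, An extension of F.~Klein's level concept, \textit{Illinois J. Math.}
\textbf{8} (1964).

\bibitem{Zy24}
D.~Zywina, Improved bounds for integral points on modular curves using Runge's method,
arXiv:2403.14904.

\end{thebibliography}
}

\end{document}
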